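\documentclass{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\newcommand{\alg}{\mathrm{alg}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\LL}{\mathbb{L}}
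\newcommand{\proj}{\mathrm{proj}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title{Breuil-Kisin-Fargues modules of geometric origin}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a smooth proper formal surface whose second cohomology does not lie in the Tannakian category generated by smooth projective varieties. We also determine the simple Breuil-Kisin-Fargues modules with complex multiplication all of whose crystalline extensions come from projective, resp.\ arbitrary, varieties. Both results rest on an obstruction to geometric origin which is finer than Griffiths transversality.
\end{abstract}

\maketitle

\section{Introduction}

Let $k=\overline{\F}_p$, let $K_0=W(k)[\frac1p]$, and let $C$ be the completion of an algebraic closure $\Kb$ of $K_0$. The letter $K$ always denotes a finite extension of $K_0$ in $\Kb$. By \cite{BMS} the cohomology of a smooth proper formal scheme over $\cO_C$ is a Breuil-Kisin-Fargues module. In \cite{Ans} J.\ Ansch\"utz proved that these modules, rigidified and taken up to isogeny, form a Tannakian category, a $p$-adic counterpart of the category of Hodge structures. He showed that its objects with complex multiplication (CM) are generated by $p$-divisible groups, and that its $\mathrm{Ext}$-groups are very large.

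This paper asks which objects come from geometry, and whether the answer depends on the kind of geometry allowed. Over the complex numbers, polarizations distinguish projective from K\"ahler manifolds, and weights distinguish projective from open varieties. Neither test has an evident $p$-adic version. Every $p$-divisible group is, up to isogeny, a factor of that of an abelian variety, and Kummer extensions occur in elliptic curves.

We work with modules defined over $\Kb$, which have an elementary description. Let $\cC$ be the category of weakly admissible filtered $(\varphi,N)$-modules $M=(D,\Fil)$, with $D$ over $K_0$ and $\Fil$ a filtration of $D_{\Kb}$. By \cite{CF} and \cite{Ber},
$$
\cC\cong\varinjlim_K\ \mathrm{Rep}^{\dR}_{\Q_p}(\mathrm{Gal}(\Kb/K)).
$$
The objects with $N=0$ form a full subcategory of Ansch\"utz's category, containing all CM objects (cf.\ \cite{HK1}). Consider the Tannakian subcategories
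$$
\cC_\proj\subseteq\cC_\alg\subseteq\cC
$$
generated by the $H^i_c(X,\Q_p)$, where $X$ runs through the smooth projective varieties, resp.\ all varieties, over $\Kb$. Both are closed under subquotients, and no condition is put on the reduction of $X$.

\begin{theorem}[cf.\ Theorem \ref{thm:surface}]
\label{intro:surface}
For every prime $p$ there are a field $K$ and a smooth proper formal scheme $\fX$ over $\cO_K$, of relative dimension $2$ and with projective special fiber, such that $H^2(\fX_C,\Q_p)$ lies in $\cC_\alg$ but not in $\cC_\proj$.
\end{theorem}

Thus this crystalline representation is not a subquotient of any sum of Tate twists of cohomology groups of smooth projective varieties, even after restriction to an open subgroup. A.\ Petrov \cite{Pet} constructed formal schemes whose Hodge \emph{numbers} are not those of a projective variety. His examples are built from formal abelian schemes and projective schemes, whose cohomology does lie in $\cC_\proj$ (cf.\ Lemma \ref{lem:abelian}).

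The \emph{weights} of $M\in\cC$ are the jumps of its filtration, so $\Q_p(1)$ has weight $-1$. Each element $x$ of
$$
t(M):=D_{\Kb}/\Fil^0
$$
defines an extension $E_x$ of the unit object by $M$. If $M$ is crystalline, these are all the crystalline extensions. Let
$$
t_\proj(M)\subseteq t_\alg(M)\subseteq t(M)
$$
be the sets of those $x$ for which $E_x$ lies in $\cC_\proj$, resp.\ $\cC_\alg$. We call a set of $\Kb$-points of a variety \emph{thin} if it is contained in a countable union of compact sets. As $k$ is infinite, Baire's theorem shows that no non-empty open subset of $K$ is thin.

\begin{theorem}[cf.\ Theorem \ref{thm:cm}]
\label{intro:cm}
Let $M$ be a simple object with CM.
\begin{itemize}
\item[i)] If all weights of $M$ lie in $\{-1,0,1\}$, then $t_\proj(M)=t(M)$.
\item[ii)] If all weights are $\geq -1$ and one is $\geq 2$, then $t_\alg(M)=t(M)$, but $t_\proj(M)$ is thin.
\item[iii)] If one weight is $\leq -2$, then $t_\alg(M)$ is thin.
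\end{itemize}
\end{theorem}

The three cases occur in rank $2$, with weights $(-1,1)$, $(-1,2)$ and $(-2,-1)$. In each of these examples $t(M)$ contains a line satisfying Griffiths transversality, so transversality does not tell them apart. The negative statements hold without CM (cf.\ Theorem \ref{thm:rigidity}), and they come from a general restriction on families.

Let $E=(D,\Fil)\in\cC$ and let $Q\subseteq\GL(D_{\Kb})$ be a connected algebraic group whose Lie algebra $\fq$ underlies a subobject of $\End(E)$. We call the orbit $Q\cdot\Fil$ \emph{special} if the weights of $\fq$ are $\geq-1$. We call it \emph{special of pure type} if $\fq$, and the Lie algebra of the Mumford-Tate group of the object $\fq$, have weights in $\{-1,0,1\}$. The basic examples are the flag varieties of local Shimura data (cf.\ also the special subvarieties of \cite{HK2}).

\begin{theorem}[cf.\ Theorem \ref{thm:curves}]
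\label{intro:curves}
Let $D$ be a $(\varphi,N)$-module and $\Gamma$ an irreducible algebraic curve in a variety of filtrations of $D_{\Kb}$. If the set of $\Fil\in\Gamma(\Kb)$ with $(D,\Fil)\in\cC_\alg$ is not thin, then $\Gamma$ lies in the closure of a special orbit. If the same holds with $\cC_\proj$ in place of $\cC_\alg$, the orbit can be chosen of pure type.
\end{theorem}

The difficulty is that the objects are only subquotients of the cohomology of unknown varieties, and that such subquotients need not come from algebraic subbundles. In Section \ref{sec:monodromy} we bound the monodromy of an arbitrary family in terms of a subquotient which exists only along a disc. This uses a first order form of the Ax-Schanuel theorem, whose proof we take from Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite{BCFN}. The idea of playing Ax-Schanuel against transversality is due to Baldi, Klingler and Ullmo \cite{BKU}, and its use for $p$-adic period maps to Lawrence and Venkatesh \cite{LV}. The classical model for Theorem \ref{intro:cm} is Griffiths' restriction on the continuous part of the Abel-Jacobi image \cite{Gri}.

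We do not obtain a complete description of $\cC_\proj$ or $\cC_\alg$. In particular we say nothing about the thin exceptional sets, nor about a fixed finite extension of $\Q_p$, all of whose subsets are thin.

\section{Monodromy and transversality}
\label{sec:monodromy}

Frobenius plays no role in this section. Zariski closures and algebraic groups are taken over $\Kb$.

For a finite dimensional $\Kb$-vector space $D$ let $\Fl(D)$ be the variety of decreasing $\Z$-filtrations with some fixed Hodge numbers. Its tangent space at $\Fil$ is $\End(D)/\Fil^0$. A tangent vector is \emph{horizontal} if it lies in $\Fil^{-1}\End(D)/\Fil^0$. An irreducible subvariety is horizontal if all tangent vectors at its smooth points are. It suffices to test this on a Zariski dense set of smooth points.

Let $Y$ be a smooth geometrically connected variety over $K$. Let $(\cE,\nabla,\Fil)$ be a filtered algebraic vector bundle on $Y$ with an integrable connection satisfying Griffiths transversality. Let $\Delta$ be a closed disc over $K$ and $\gamma\colon\Delta\to Y^\an$ a morphism with Zariski dense image. We assume that $\gamma^\ast\cE$ has a basis of horizontal sections, and write $D$ for their $\Kb$-span. Each $u\in\Delta(\Kb)$ then defines a filtration $\Fil_u$ of $D$. ``Almost all $u$'' means all but finitely many.

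Let $H\subseteq\GL(D)$ be the differential Galois group of $\cE$ and $\fh$ its Lie algebra. We assume that
\begin{center}
the identity component $H^\circ$ has no non-trivial character.
\end{center}
On the variety $\Pi$ of pairs $(y,g)$, with $y\in Y$ and $g\colon D\cong\cE_y$, there is the $\End(D)$-valued $1$-form $\omega=g^{-1}\nabla g$, and $d\omega=-\omega\wedge\omega$. The horizontal basis lifts $\gamma$ to a map $\sigma\colon\Delta\to\Pi^\an$ with $\sigma^\ast\omega=0$. Let $V$ be the Zariski closure of its image. It is irreducible, and it lies in the Picard-Vessiot torsor of $\cE$, on which $\omega$ takes values in $\fh$.

\begin{lemma}[cf.\ \cite{BCFN}]
\label{lem:ax}
The map $\omega\colon T_vV\to\fh$ is surjective for all $v$ in a dense open subset of $V$.
\end{lemma}

\begin{proof}
Through $\sigma$ the function field $R$ of $V$ embeds into $\Kb((u))$. Let $\mathcal{K}$ and $\mathcal{A}$ be the kernel and the image of
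$$
\omega\colon\mathrm{Der}_{\Kb}(R)\to\fh\otimes R.
$$
For $\xi\in\mathcal{K}$ and any derivation $\eta$ the equation for $d\omega$ gives $\xi(\omega(\eta))=\omega([\xi,\eta])$. Hence $\mathcal{A}$ is stable under $\xi$, and so $\xi$ kills the entries of the reduced echelon basis of $\mathcal{A}$. The derivation $\frac{d}{du}\colon R\to\Kb((u))$ lies in $\mathcal{K}\otimes_R\Kb((u))$ because $\sigma^\ast\omega=0$. These entries are therefore constant, i.e., $\mathcal{A}=\mathfrak{a}\otimes R$ for a subspace $\mathfrak{a}\subseteq\fh$. By the equation for $d\omega$ it is a Lie subalgebra.

Let $A\subseteq H^\circ$ be the smallest algebraic subgroup whose Lie algebra contains $\mathfrak{a}$. The pullback of $\cE$ to $V$ has a connection matrix with values in $\mathfrak{a}$, so its Galois group is conjugate to a subgroup of $A$ (cf.\ \cite[Proposition 1.31]{vdPS}). As $V\to Y$ is dominant, that group has the dimension of $H$. Thus $A=H^\circ$, and $\mathfrak{a}\supseteq[\fh,\fh]$ by \cite[Corollary 7.9]{Bor}. The abelianization of $H^\circ$ is a vector group, so every subspace of its Lie algebra is algebraic. Hence $\mathfrak{a}=\fh$.
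\end{proof}

Now let $D_1\subseteq D_2\subseteq D$ be subspaces such that the dimensions of the $D_j\cap\Fil^i_u$ do not depend on $u$. Set $\overline{D}:=D_2/D_1$, let $\fp\subseteq\End(D)$ be the stabilizer of $D_1$ and $D_2$, and define $\fk$ by the exact sequence
$$
0\to\fk\to\fp\xrightarrow{r}\End(\overline{D})\to 0.
$$

\begin{proposition}
\label{prop:bound}
Assume that the Zariski closure $\Gamma\subseteq\Fl(\overline{D})$ of the filtrations induced by the $\Fil_u$ is horizontal. Then for almost all $u$
$$
\fh\subseteq\fk+\Fil^{-1}_u\End(D).
$$
\end{proposition}

\begin{proof}
The filtrations of $D$ with the given Hodge numbers on $D_1$ and $D_2$ form one orbit of the parabolic group with Lie algebra $\fp$. This orbit maps smoothly to $\Fl(\overline{D})$. Let $W$ be the preimage of the smooth locus of $\Gamma$. A tangent vector of $W$ is represented by some $X\in\fp$ with $r(X)\in\Fil^{-1}\End(\overline{D})$. A common splitting of the flag and the filtration shows that $r$ maps $\fp\cap\Fil^{-1}$ onto $\Fil^{-1}\End(\overline{D})$. Hence $X\in\fk+\Fil^{-1}$.

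Consider the morphism
$$
\pi\colon\Pi\to\Fl(D),\quad (y,g)\mapsto g^{-1}(\Fil_y).
$$
For a local section $s$ of $\Fil^i\cE$ we have $d(g^{-1}s)=g^{-1}\nabla s-\omega\, g^{-1}s$. Griffiths transversality therefore gives
$$
d\pi(\xi)\equiv-\omega(\xi)\mod\Fil^{-1}\End(D)
$$
for every tangent vector $\xi$. The locally closed set $\pi^{-1}(W)$ contains almost all $\sigma(u)$, hence a dense open subset of $V$. Shrink this subset so that Lemma \ref{lem:ax} holds on it. It still contains almost all $\sigma(u)$. At such a point every element of $\fh$ is of the form $\omega(\xi)$ with $d\pi(\xi)$ tangent to $W$, and the claim follows.
\end{proof}

\section{Families of geometric objects}
\label{sec:families}

We fix a branch of the $p$-adic logarithm, and we use the same letter for an object of $\cC$ and its underlying $\Kb$-vector space. Morphisms in $\cC$ are strict. For subobjects $A,B\subseteq M$, strictness of $M/(A\cap B)\hookrightarrow M/A\oplus M/B$ gives
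\begin{equation}
\label{eq:strict}
(A+\Fil^0M)\cap(B+\Fil^0M)=(A\cap B)+\Fil^0M.
\end{equation}
The Mumford-Tate group $G_M$ is the identity component of the Zariski closure of the Galois action on the representation attached to $M$. Its Lie algebra is a subobject $\fg_M\subseteq\End(M)$.

\begin{definition}
Let $S$ be a smooth variety in characteristic $0$. A morphism $f\colon X\to S$ is \emph{good} if $X$ is the complement of a closed subscheme in a proper $S$-scheme, and this pair has a cubical hyperresolution by smooth projective $S$-schemes which remains one after base change. A local system $\LL$ on $S$ is \emph{geometric} if it is obtained from sheaves $R^if_!\Q_p$, with $f$ good, by sums, tensor products and duals. It is \emph{pure} if the $f$ can be chosen smooth and projective.
\end{definition}

By spreading out, every object of $\cC_\alg$ (resp.\ $\cC_\proj$) is a subquotient of the stalk at a $\Kb$-point of a geometric (resp.\ pure) local system on a variety over $\Q$. There are only countably many such local systems. For a geometric $\LL$ on a variety $S$ over $K$ we use the following known facts.

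\begin{itemize}
\item[(G1)] $\LL$ is de Rham, and $D_\dR(\LL)$ is the analytification of the filtered Gauss-Manin connection $\cE$. This is \cite[Theorem 8.8]{Sch}, applied to the hyperresolution. The functor $D_\dR$ is an exact tensor functor on de Rham local systems and commutes with pullback \cite[Theorem 3.9]{LZ}. As $\cE$ is regular with rational exponents, its horizontal sections over $S^\an$ are algebraic \cite[Chapter IV]{AB}.
\item[(G2)] The differential Galois group of $\cE$ and the geometric monodromy group of $\LL$ are both, after extension of scalars, the Zariski closure of the Betti monodromy. Its identity component is semisimple if $\LL$ is pure \cite[4.2.6, 4.2.9]{Del}. In general it is thus an extension of a semisimple group by a unipotent group, and has no non-trivial character.
\item[(G3)] Every point of $S(K)$ has a neighbourhood $B$, a closed polydisc, with the following property. After a finite extension of $K$ there are a $(\varphi,N)$-module $D$ and a horizontal isomorphism $D\otimes_{K_0}\cO_B\cong\cE_{|B}$ which identifies the object of $\cC$ attached to $\LL_b$ with $(D,\Fil_b)$ for every $b\in B(\Kb)$. This is Shimizu's theorem that $\LL$ is potentially horizontal semistable near a classical point \cite{Shi}.
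\end{itemize}

\begin{definition}
Let $\gamma\colon\Delta\to B$ be a map from a closed disc to a polydisc as in (G3), and put $M_u:=(D,\Fil_{\gamma(u)})$. Let $D_1\subseteq D_2\subseteq D$ be sub-$(\varphi,N)$-modules which define subobjects of every $M_u$, with Hodge numbers independent of $u$. We call the family of subquotients
$$
E_u=(D_2/D_1,\Fil_u),\quad u\in\Delta(\Kb),
$$
a \emph{geometric arc}. It is \emph{pure} if $\LL$ is pure.
\end{definition}

The derivative of a geometric arc is horizontal. The next lemma produces arcs. It works because the possible subquotients depend on parameters in $\Q_p$, which is $\sigma$-compact, whereas $K$ is not.

\begin{lemma}
\label{lem:arcs}
Let $\overline{D}$ be a $(\varphi,N)$-module and $A\subseteq\Fl(\overline{D}_{\Kb})$ a locally closed subvariety. Assume that the set of $\Fil\in A(\Kb)$ with $(\overline{D},\Fil)$ in $\cC_\alg$ (resp.\ $\cC_\proj$) is not thin. Then there is a non-constant geometric (resp.\ pure) arc with underlying module $\overline{D}$ and filtrations in $A$.
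\end{lemma}

\begin{proof}
Each $K$ is a separable metric space, and by Krasner's lemma there are countably many $K$. Hence countably many pairs $(B,D)$ as in (G3) account for all stalks of all the local systems in question.

Suppose $(\overline{D},\Fil)$ is the subquotient $D_2/D_1$ of $(D,\Fil_b)$. Isocrystals over $k$ are semisimple. So there are $\varphi$-equivariant maps $a\colon D\to D$ with image $D_1$ and $i\colon\overline{D}\to D$ lifting the isomorphism $\overline{D}\cong D_2/D_1$. The pair $\theta=(a,i)$ lies in the finite dimensional $\Q_p$-vector space
$$
\Theta:=\End_\varphi(D)\times\Hom_\varphi(\overline{D},D),
$$
which we view inside the affine space $\mathbb{A}:=\End(D)\times\Hom(\overline{D},D)$ over $K_0$. Call $(b,\theta)$ a witness of $\Fil$.

Fix the rank of $a$ and the Hodge numbers of $D_1$ and $D_2$. The conditions that $\mathrm{im}(a)$ and $\mathrm{im}(a)+\mathrm{im}(i)$ have these invariants, and that the induced filtration of $\overline{D}$ lies in $A$, define a locally closed analytic subspace of $B\times\mathbb{A}^\an$. It is a countable union of affinoids. A countable union of thin sets is thin. We can therefore find $(B,D)$, one such affinoid $Z$, a field $K$ over which everything is defined, a compact set $\Theta_0\subseteq\Theta$, and a set $\Omega\subseteq Z(K)$ of witnesses with $\theta\in\Theta_0$, such that $c(\Omega)$ is not thin. Here $c\colon Z\to A^\an$ is the map giving the induced filtration.

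Replace $Z$ by a reduced Zariski closed subspace which is minimal with the property that $c(\Omega\cap Z)$ is not thin. Then $Z$ is irreducible. Let $Z^\circ$ be the dense Zariski open subspace where $Z$ is smooth and the projection $\theta\colon Z\to\mathbb{A}^\an$ has maximal rank. By minimality $c(\Omega\cap Z^\circ)$ is not thin.

By the constant rank theorem, $Z^\circ(K)$ is covered by countably many products $U_1\times U_2$ of closed polydiscs on which $\theta$ factors through a map embedding $U_1(K)$ as a closed subset of $\mathbb{A}(K)$. The preimage $\Theta_1\subseteq U_1(K)$ of $\Theta_0$ is compact. If $c$ is constant on each slice $\{u_1\}\times U_2$ meeting $\Omega$, then the points of $\Omega$ in this chart are mapped into the compact set $c(\Theta_1\times\{0\})$. This cannot happen for all charts. So $c$ is non-constant on a slice meeting $\Omega$, and then on a disc in this slice.

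Along the slice $\theta$ is that of a witness, so $D_1$ and $D_2$ are fixed sub-$(\varphi,N)$-modules. Their Hodge numbers are constant, and their Hodge and Newton degrees agree at the witness. They are thus subobjects at every point of the slice, and the disc is the required arc.
\end{proof}

Fix a geometric arc. Let $Y$ be the smooth locus of the Zariski closure of $\gamma(\Delta)$ in $S$. We allow ourselves to shrink $\Delta$ and to enlarge $K$, and so we may assume $\gamma(\Delta)\subseteq Y^\an$. By (G2) we are in the situation of Section \ref{sec:monodromy}, whose notation we keep. Note that $\fk\subseteq\fp$ are subobjects of $\End(M_u)$, and that $r$ is a morphism in $\cC$.

\begin{lemma}
\label{lem:monodromy}
For every $u$ the space $\fh$ is the subobject of $\End(M_u)$ given by the Lie algebra of the geometric monodromy group of $\LL_{|Y}$. The derivative of $u\mapsto\Fil_{\gamma(u)}$ lies in $(\fh+\Fil^0)/\Fil^0$.
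\end{lemma}

\begin{proof}
All characters of the Betti monodromy group have finite order. By Chevalley's theorem this group is therefore the pointwise stabilizer of its invariants in some tensor construction $T$. The geometric invariants in $T(\LL)_{|Y}$ form a local system pulled back from a de Rham representation $I$ of $\mathrm{Gal}(\Kb/K)$. So $D_\dR(I)$ consists of horizontal sections of $T(\cE)$ over $Y^\an$. They are algebraic by (G1), and by (G2) and a dimension count they are all the horizontal sections. It follows that we have an exact sequence
$$
0\to\fh\to\End(M_u)\to\Hom(I,T(M_u))
$$
in $\cC$, which proves the first claim. The derivative is an element of $\mathrm{gr}^{-1}\End(M_u)$. It kills $\mathrm{gr}\,D_\dR(I)$ because the filtration of $D_\dR(I)$ is constant. As $\mathrm{gr}$ is exact on $\cC$, it lies in $\mathrm{gr}^{-1}\fh$.
\end{proof}

\begin{proposition}
\label{prop:special}
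Let $E_u$ be a geometric arc whose Zariski closure in $\Fl(\overline{D}_{\Kb})$ is horizontal. Then there is a connected algebraic group $Q\subseteq\GL(\overline{D}_{\Kb})$ with Lie algebra $\fq$ such that, after shrinking $\Delta$, the following holds for all $u$.
\begin{itemize}
\item[i)] $\fq$ is a subobject of $\End(E_u)$ with weights $\geq-1$.
\item[ii)] The derivative of the arc lies in $(\fq+\Fil^0)/\Fil^0$.
\item[iii)] If the arc is pure, the weights of $\fq$ and of $\fg_\fq$ lie in $\{-1,0,1\}$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $H_1$ be the identity component of the stabilizer of $D_1\subseteq D_2$ in $H$, and let $Q$ be its image in $\GL(\overline{D}_{\Kb})$. Then $\fq=r(\fh\cap\fp)$, which is a subobject by Lemma \ref{lem:monodromy}. Shrink $\Delta$ so that Proposition \ref{prop:bound} holds for all $u$. An element of $\fh\cap\fp$ is then the sum of an element of $\fk$ and an element of $\fp\cap\Fil^{-1}$. Applying $r$ proves i).

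The Hodge numbers of $D_1$ and $D_2$ are constant, so the derivative of $\Fil_{\gamma(u)}$ lies in $\fp+\Fil^0$. It also lies in $\fh+\Fil^0$, hence in $(\fh\cap\fp)+\Fil^0$ by \eqref{eq:strict}. This proves ii).

Assume the arc is pure, so that $\fh$ is semisimple. The group $H_1$ has a counterpart on the Galois representation, which is normalized by the connected group $G_{M_u}$. Hence the Lie algebra $\mathfrak{u}$ of its unipotent radical is a subobject. It acts by zero on the composition factors of the $H_1$-module $\fh$, so it is orthogonal to $\fh\cap\fp$ for the Killing form of $\fh$. We obtain an embedding
$$
\mathfrak{u}\hookrightarrow(\fh/\fh\cap\fp)^\vee
$$
in $\cC$. By Proposition \ref{prop:bound} the subobject $\fh/\fh\cap\fp$ of $\End(M_u)/\fp$ has weights $\geq-1$. Thus $\mathfrak{u}$ has weights $\leq1$. The quotient $\fq/r(\mathfrak{u})$ is the Lie algebra of a reductive group. The group $G_{M_u}$ acts trivially on its center and preserves the Killing form of its derived algebra. So this quotient is self-dual, and its weights are $\leq1$ by i). This proves the statement about $\fq$.

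Now apply what we have shown to the pure local system $\End(\LL)$ and the flag $\fh\cap\fk\subseteq\fh\cap\fp$. After shrinking $\Delta$ these define a pure arc with underlying space $\fq$. Its filtration is induced by that of $\End(E_u)$. Horizontality passes to tensor constructions and to fixed subspaces, so the Zariski closure of this arc is again horizontal. Hence the Lie algebra
$$
\fq':=\mathrm{im}\big(\{X\in\fh\mid \mathrm{ad}(X)\text{ preserves }\fh\cap\fk\text{ and }\fh\cap\fp\}\to\End(\fq)\big)
$$
has weights in $\{-1,0,1\}$. An element of $\fg_{M_u}$ acts on $\fh$ by a derivation preserving the flag, and every derivation of $\fh$ is inner. Therefore $\fg_\fq\subseteq\fq'$, which completes iii).
\end{proof}

\begin{theorem}
\label{thm:curves}
Let $\overline{D}$ be a $(\varphi,N)$-module and $\Gamma\subseteq\Fl(\overline{D}_{\Kb})$ an irreducible curve. If the points of $\Gamma$ defining objects of $\cC_\alg$ (resp.\ $\cC_\proj$) do not form a thin set, then $\Gamma$ lies in the closure of a special orbit (resp.\ a special orbit of pure type).
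\end{theorem}

\begin{proof}
Lemma \ref{lem:arcs} gives a non-constant arc in $\Gamma$. The tangent line of $\Gamma$ is then horizontal at infinitely many points, so $\Gamma$ is horizontal. Take $Q$ as in Proposition \ref{prop:special}. At the Zariski dense set of points $(g,\Fil_u)$ with $u$ general, the image of the differential of $Q\times\Gamma\to\Fl(\overline{D}_{\Kb})$ is the tangent space of the $Q$-orbit, by ii). So the irreducible variety $\overline{Q\cdot\Gamma}$ has the dimension of $Q\cdot\Fil_u$ for general $u$, and it is the closure of that orbit.
\end{proof}

\section{Extensions of CM Breuil-Kisin-Fargues modules}
\label{sec:extensions}

Let $M=(D,\Fil)\in\cC$ and $x\in t(M)$. The extension $E_x$ has underlying module $D\oplus K_0e$, with $\varphi(e)=e$ and $Ne=0$. Its filtration is generated by that of $M$ and by $e+x$ in degree $0$. The class of $E_x$ is $\Q_p$-linear in $x$. Baer sums are subquotients of direct sums, so $t_\proj(M)$ and $t_\alg(M)$ are $\Q_p$-subspaces when they are not empty. If one of them equals $t(M)$, the same holds for every subquotient of $M$, because $t$ is exact.

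\begin{theorem}
\label{thm:rigidity}
Let $M\in\cC$ be simple.
\begin{itemize}
\item[i)] If $t_\alg(M)$ is not thin, the weights of $M$ are $\geq-1$.
\item[ii)] If $t_\proj(M)$ is not thin, the weights of $M$ and of $\fg_M$ lie in $\{-1,0,1\}$.
\end{itemize}
\end{theorem}

\begin{proof}
The filtrations of the $E_x$ identify $t(M)$ with a locally closed subvariety of a flag variety. Its tangent space at $x$ is the image of the subobject
$$
M=\Hom(E_x/M,M)\subseteq\End(E_x).
$$
Lemma \ref{lem:arcs} gives a non-constant geometric (resp.\ pure) arc $E_{x(u)}$. Its derivative is horizontal, so $x(u)$ stays in a translate of $\Fil^{-1}M/\Fil^0M$. This affine space is horizontal, and Proposition \ref{prop:special} applies.

Choose $u$ where the derivative is not zero. It lies in $\fq+\Fil^0$ and in $M+\Fil^0$, so $\fq\cap M\neq0$ by \eqref{eq:strict}. As $M$ is simple, $M\subseteq\fq$. Then $\fg_M$ is a quotient of $\fg_\fq$, and both claims follow from Proposition \ref{prop:special}.
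\end{proof}

We turn to constructions. The first one is well known.

\begin{lemma}
\label{lem:abelian}
An object $M\in\cC$ with $N=0$ and weights in $\{0,1\}$ is a direct summand of $H^1$ of an abelian variety with good reduction.
\end{lemma}

\begin{proof}
By \cite[Corollary 2.2.6]{Kis} the object $M\oplus M^\vee(-1)$ comes from a $p$-divisible group over some $\cO_K$. A multiple of its symplectic form is a quasi-polarization. Every symmetric Newton polygon is that of an abelian variety over $k$ \cite{Tat}, and a symplectic isocrystal over $k$ is determined by its Newton polygon \cite{RR}. So the special fiber, with a multiple of its quasi-polarization, is the $p$-divisible group of a polarized abelian variety. The Serre-Tate theorem lifts this polarized abelian variety, and the lift is algebraic by Grothendieck's existence theorem.
\end{proof}

The second construction has no analog over the complex numbers. The vanishing cohomology of hypersurface sections is an irreducible local system. Nevertheless, on a $p$-adic disc a single unit root of Frobenius cuts a trivial subobject out of every stalk.

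\begin{theorem}
\label{thm:inversion}
Let $X$ be the generic fiber of a smooth projective scheme over $\cO_K$, let $n\geq1$, and put $M=H^n(X_{\Kb},\Q_p(1))$. Then
$$
t_\alg(M)=t(M)=H^n(X_{\Kb},\cO).
$$
\end{theorem}

\begin{proof}
We may assume that $X$ is geometrically connected. By Bertini's theorem on the special fiber and the weak Lefschetz theorem we may also assume that $\dim X=n$.

\emph{Step 1: a unit root.} The special fiber descends to a smooth projective variety $X_0$ over a finite field $\F_q$ with $X_0(\F_q)\neq\emptyset$. For a smooth hypersurface section $Y_0$, the trace formula, weak Lefschetz and duality in crystalline cohomology (cf.\ \cite{KM}) give
$$
\#Y_0(\F_q)=c_0+(-1)^{n-1}\,\mathrm{Tr}\big(\mathrm{Frob}_q\mid H^{n-1}(Y_0)/H^{n-1}(X_0)\big),
$$
with $c_0$ depending only on $X_0$. By \cite[Theorem 1.2]{Poo} there is a smooth $Y_0$ without rational points, and there is one with exactly one rational point. The two traces differ by $\pm1$. So for one of the two sections Frobenius has an eigenvalue on $H^{n-1}(Y_0)/H^{n-1}(X_0)$ which is a $p$-adic unit.

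Let $S$ be the variety of equations of the same degree which cut out smooth divisors $Y_s\subseteq X$. Lifting the equation of $Y_0$ gives a point of $S(K)$ at which the vanishing cohomology $V_s\subseteq H^{n-1}(Y_s)$ is crystalline and has $0$ among its slopes.

\emph{Step 2: a family of extensions.} Let $P$ be the primitive part of $M$. It is a direct summand with $t(P)=t(M)$. The Gysin sequence reads
$$
0\to P\to H^n(X\setminus Y_s)(1)\to V_s\to0.
$$
By duality the middle terms are the stalks of a geometric local system. Choose $(B,D)$ for it as in (G3), around the point just found. The constant subobject $P$ corresponds to a fixed $D_P\subseteq D$. By Step 1 and the Dieudonn\'e-Manin theorem there is $e\in D\setminus D_P$ with $\varphi(e)=e$ and $Ne\in D_P$.

The weights of $V_b$ are $\geq0$, so the image $\overline{e}$ of $e$ spans a trivial subobject of $V_b$ for every $b\in B(\Kb)$. Its preimage is an extension of the unit by $P$ which lies in $\cC_\alg$. This extension has $e+c(b)$ in $\Fil^0$, for an analytic map
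$$
c\colon B\to t(P).
$$
The Baer difference of the extensions at $b$ and $b'$ is $E_{c(b)-c(b')}$. Hence $c(b)-c(b')\in t_\alg(P)$.

\emph{Step 3: no non-zero linear form is constant on $c(B)$.} A linear form on $t(P)$ is a differential $\alpha\in H^0(X_{\Kb},\Omega^n)$. It defines an algebraic section $s\mapsto\alpha_s\in\Fil^nH^n_\dR(X,Y_s)$ of the dual bundle. This section annihilates $\Fil^0$ of $H^n(X\setminus Y_s)(1)$, so
$$
\langle\alpha,c(b)\rangle=-\langle\alpha_b,e\rangle.
$$
Let $g$ be the equation of $Y_s$ and $\dot g$ a tangent vector of $S$. The class $\nabla_{\dot g}\alpha_s$ lies in the subbundle $V_s^\vee=H^{n-1}_\dR(Y_s)/H^{n-1}_\dR(X)$. Up to sign it is the class of the residue of $\dot g\alpha/g$ along $Y_s$. This is the usual formula for the derivative of an integral over a chain with moving boundary. The residue is a vanishing class, and for $\alpha\neq0$ and general $(g,\dot g)$ it is not zero.

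The connection $V^\vee$ is absolutely irreducible (cf.\ \cite[\S 3.2.3]{Voi}), so the sections $\nabla_{\dot g}\alpha_s$ and their derivatives generate it. If $\langle\alpha,c\rangle$ were constant, the horizontal section $\overline{e}\neq0$ would annihilate all of them on $B$. This is impossible.

\emph{Step 4.} By Step 3 there are $b_1,\dots,b_m\in B(\Kb)$ such that the images of the differentials of $c$ at these points span $t(P)$. The map
$$
B^m\to t(P),\quad(b_i')\mapsto\sum_i\big(c(b_i')-c(b_i)\big)
$$
is then smooth at $(b_i)$, so its image contains all $\Kb$-points of a polydisc around $0$. The image lies in the $\Q_p$-vector space $t_\alg(P)$, which is therefore all of $t(P)$. The same follows for $M$.
\end{proof}

Recall that the CM objects, i.e., those for which $G_M$ is a torus, are the representations of the $p$-adic Serre group (\cite{Ans}, and \cite[\S2]{Ser} on the Galois side). The characters of this group are the locally constant functions
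$$
\Phi\colon\mathrm{Gal}(\overline{\Q}_p/\Q_p)\to\Z.
$$
The Galois orbit of $\Phi$ defines a simple crystalline object $M_\Phi$. We choose signs so that its weights are the values of $\Phi$. Then $M_{-\Phi}=M_\Phi^\vee$, and $M_{\Phi+\Psi}$ is a direct summand of $M_\Phi\otimes M_\Psi$.

\begin{theorem}
\label{thm:cm}
Let $M=M_\Phi$. If $|\Phi|\leq1$, then $t_\proj(M)=t(M)$, and otherwise $t_\proj(M)$ is thin. If $\Phi\geq-1$, then $t_\alg(M)=t(M)$, and otherwise $t_\alg(M)$ is thin.
\end{theorem}

\begin{proof}
Both statements about thinness are contained in Theorem \ref{thm:rigidity}.

If $|\Phi|\leq1$, then $\Phi$ is a difference of two functions with values in $\{0,1\}$. So $M\subseteq\Hom(A,A')$ for crystalline $A$ and $A'$ with weights in $\{0,1\}$. An element $x\in t(M)$ defines a crystalline extension $E$ of $A$ by $A'$, and $E_x$ is a subobject of $\Hom(A,E)$. By Lemma \ref{lem:abelian} both $A$ and $E$ lie in $\cC_\proj$.

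If $\Phi\geq-1$, write $\Phi+1=\Phi_1+\dots+\Phi_n$ with $n\geq1$ and each $\Phi_i$ taking values in $\{0,1\}$. By Lemma \ref{lem:abelian} and the K\"unneth formula, $M$ is a direct summand of $H^n(X)(1)$ for a product $X$ of abelian varieties with good reduction. Now apply Theorem \ref{thm:inversion}.
\end{proof}

\section{A formal surface not of projective origin}
\label{sec:surface}

We first find an elliptic surface with large Mumford-Tate group. We then reglue it by translations, as in Kodaira's construction of non-algebraic complex elliptic surfaces.

A general pencil of plane cubics over $k$ gives a rational Weierstrass surface whose singular fibers are irreducible and nodal. Pull it back along the purely inseparable map $\mathbb{P}^1\to\mathbb{P}^1$ of degree $d:=p^2$. The result is a Weierstrass surface of height $d$ with singularities of type $A_{d-1}$. Its minimal resolution $X_0$ is a purely inseparable cover of a rational surface, hence unirational. So $H^2_{\mathrm{crys}}(X_0)$ is isoclinic of slope $1$.

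By a \emph{lift} we mean a smooth Weierstrass surface $X$ over some $K$ whose equation reduces to the given one. By \cite{Art}, after enlarging $K$, the Weierstrass model over $\cO_K$ has a simultaneous resolution with special fiber $X_0$. Completing it gives a smooth proper formal model $\fX_0$ of $X$, with a map $\pi$ to the formal projective line. We have
$$
\Omega^2_X=\pi^\ast(\Omega^1_{\mathbb{P}^1}(d)),\qquad h^{2,0}(X)=d-1\geq2.
$$
Let $f$ and $z$ be the classes of a fiber and of the zero section. They give an orthogonal decomposition
$$
H^2(X)(1)=T\oplus\langle f,z\rangle,
$$
where $T$ has rank $12d-4$, slope $0$ and weights $-1,0,1$.

\begin{lemma}
\label{lem:generic}
There is a lift for which $T$ is simple and $\fg_T$ has $-2$ among its weights.
\end{lemma}

\begin{proof}
It suffices to make $\Lambda^2T$ simple. Then $T$ is simple, and the non-zero subobject $\fg_T$ of $\mathfrak{so}(T)\cong\Lambda^2T$ is everything. It has the weight $-2$ because $h^{2,0}\geq2$.

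Apply (G3) to the family of all smooth Weierstrass surfaces of height $d$, at some lift. Take $B$ so small that all its points are lifts, and let $D$ be the isocrystal of $T$. The monodromy of this family has finite index in the orthogonal group of the lattice $\langle f,z\rangle^\perp$ \cite[Theorem 4.10]{dJF}. The Zariski closure of the filtrations $\Fil_b$ is stable under the differential Galois group, so it is a full orbit of $\mathrm{SO}(D_{\Kb})$.

Let $D'\subsetneq\Lambda^2D$ be a sub-isocrystal of rank $j>0$, and let $v\in\Lambda^j(\Lambda^2D)$ span its determinant. It defines a subobject at $b$ if and only if $v\in\Fil^0_b$. Suppose this holds for all $b$, and hence on the whole orbit. Let $\mu$ be any conjugate of the Hodge cocharacter in $\mathrm{SO}(D_{\Kb})$. As $\mu^{-1}$ is also a conjugate, $v$ has only non-negative weights for both, so $\mu$ fixes $v$. These $\mu$ generate $\mathrm{SO}(D_{\Kb})$, which acts irreducibly on $\Lambda^2D_{\Kb}$. This is a contradiction.

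Pairing $v$ with a fixed finite set of generators of the annihilator of $\Fil^0$ thus gives a non-zero tuple $F_v$ of elements of the Tate algebra $\cO(B)$, depending linearly on $v$. As $D$ has slope $0$, the $D'$ of rank $j$ are the points of a Grassmannian over $\Q_p$. So we may take $v$ in a compact set. Scale each $F_v$ by a power of a uniformizer of $K$ to have Gauss norm $1$. By compactness the reductions form a finite set of non-zero tuples of polynomials over $k$. Choose a $k$-point at which none of these tuples vanishes, for any $j$. At a point $b\in B(K)$ above it the object $\Lambda^2T$ is simple.
\end{proof}

Fix such a lift. Cover the formal projective line by affine opens $U_0$ and $U_1$ such that $\pi$ is smooth over $U_{01}:=U_0\cap U_1$. The Lie algebra of the elliptic fibration is $\cO(-d)$. Choose $\xi\in\Gamma(U_{01},\cO(-d))$, divisible by $p^2$, whose class
$$
\lambda\in H^1(\mathbb{P}^1_K,\cO(-d))=H^0(X,\Omega^2_X)^\vee\subseteq t(T)
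$$
is not zero. Over $\cO_K\langle s\rangle$ glue the constant families $\pi^{-1}(U_0)$ and $\pi^{-1}(U_1)$ along translation by the section $\exp(s\xi)$. This gives a smooth proper formal family which is constant modulo $p$. Let $\fX_s$ be its fiber at $s\in\cO_K$. The special fiber of $\fX_s$ is the projective surface $X_0$.

\begin{theorem}
\label{thm:surface}
The object $H^2(\fX_{s,C},\Q_p)$ lies in $\cC_\alg$ for every $s\in\cO_K$. It lies in $\cC_\proj$ only for $s$ in a thin subset of $\cO_K$.
\end{theorem}

\begin{proof}
By \cite[Theorem 1.1]{BMS} this object is crystalline, with isocrystal $H^2_{\mathrm{crys}}(X_0)[\frac1p]$ and the Hodge filtration of $\fX_s$. As the family is constant modulo $p$, the resulting identification of the de Rham cohomologies of the fibers is parallel transport for the Gauss-Manin connection \cite{BO}.

Translation by a section preserves relative $2$-forms. Hence each $\alpha\in H^0(X,\Omega^2_X)$ defines a form $\alpha_s$ on the generic fiber of the family, and these forms span $\Fil^2$. We compute $\nabla\alpha_s$ in the \v{C}ech-de Rham complex. On each of the two charts the product structure lifts $\partial_s$ to a vector field whose Lie derivative kills $\alpha_s$. On the overlap the two lifts differ by the invariant vertical vector field $\xi$. So $\nabla_{\partial_s}\alpha_s$ is represented, up to a sign independent of $\alpha$, by the contraction of $\alpha$ with $\xi$. This is the pullback of a $1$-form on $U_{01}$ whose class in $H^1(\mathbb{P}^1,\Omega^1)$ is $\lambda(\alpha)$ times the class of a point. Therefore
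$$
\alpha_s=\alpha\pm s\lambda(\alpha)f,
$$
as $f$ is horizontal.

Put $M_s:=H^2(\fX_{s,C},\Q_p(1))$. Its $\Fil^0$ is the orthogonal complement of the $\alpha_s$. It contains $f$, so $f$ spans a trivial subobject. Since $f\cdot z=1$, for $\tau\in T$ the vector $z+\tau$ lies in $\Fil^0$ exactly when $\tau\cdot\alpha=\mp s\lambda(\alpha)$ for all $\alpha$. In other words,
$$
M_s/\langle f\rangle\cong E_{\mp s\lambda},
$$
an extension of the unit by $T$. By Lemma \ref{lem:generic} and Theorem \ref{thm:rigidity}, ii) the set $t_\proj(T)$ is thin. This proves the second claim.

By Theorem \ref{thm:inversion}, $E_{\mp s\lambda}$ lies in $\cC_\alg$ if $X$ has a smooth projective model. Our model $\fX_0$ need not be projective, but good reduction was used only in Step 1 of that proof, to find a smooth hypersurface section whose vanishing cohomology contains a trivial subobject. We find one directly. Embed the Weierstrass model in a projective space over $\cO_K$. Its special fiber is defined over a finite field and has finitely many singular points. By \cite[Theorem 1.2]{Poo} it has smooth hypersurface sections which avoid them, one without rational points and one with exactly one. These curves are connected and lift to smooth sections $Y$ of $X$. The traces of Frobenius on their first cohomology differ by $1$, so one of them has a unit root. As $H^1(X)=0$, all of $H^1(Y)$ is vanishing cohomology. Steps 2 to 4 now apply unchanged, and $E_{\mp s\lambda}\in\cC_\alg$.

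Finally, $G_{M_s}$ acts by isometries fixing $f$. Such an isometry which is trivial modulo $f$ has the form $x\mapsto x+\ell(x)f$, with $\ell(x)(f\cdot y)+\ell(y)(f\cdot x)=0$ for all $x,y$. This forces $\ell=0$. So $M_s/\langle f\rangle$ is a faithful representation of $G_{M_s}$, and the Tannakian category it generates contains $M_s$. This proves the first claim.
\end{proof}

As $\cO_K$ is not thin, Theorem \ref{intro:surface} follows.

\begin{thebibliography}{99}

\bibitem{AB} Y.\ Andr\'e and F.\ Baldassarri, \emph{De Rham cohomology of differential modules on algebraic varieties}, Progr.\ Math.\ 189, Birkh\"auser, 2001.

\bibitem{Ans} J.\ Ansch\"utz, \emph{Breuil-Kisin-Fargues modules with complex multiplication}, J.\ Inst.\ Math.\ Jussieu 20 (2021).

\bibitem{Art} M.\ Artin, \emph{Algebraic construction of Brieskorn's resolutions}, J.\ Algebra 29 (1974).

\bibitem{BKU} G.\ Baldi, B.\ Klingler and E.\ Ullmo, \emph{On the distribution of the Hodge locus}, Invent.\ Math.\ 235 (2024).

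\bibitem{Ber} L.\ Berger, \emph{Repr\'esentations $p$-adiques et \'equations diff\'erentielles}, Invent.\ Math.\ 148 (2002).

\bibitem{BO} P.\ Berthelot and A.\ Ogus, \emph{$F$-isocrystals and de Rham cohomology I}, Invent.\ Math.\ 72 (1983).

\bibitem{BMS} B.\ Bhatt, M.\ Morrow and P.\ Scholze, \emph{Integral $p$-adic Hodge theory}, Publ.\ Math.\ IH\'ES 128 (2018).

\bibitem{BCFN} D.\ Bl\'azquez-Sanz, G.\ Casale, J.\ Freitag and J.\ Nagloo, \emph{A differential approach to Ax-Schanuel, I}, arXiv:2102.03384.

\bibitem{Bor} A.\ Borel, \emph{Linear algebraic groups}, second edition, Springer, 1991.

\bibitem{CF} P.\ Colmez and J.-M.\ Fontaine, \emph{Construction des repr\'esentations $p$-adiques semi-stables}, Invent.\ Math.\ 140 (2000).

\bibitem{dJF} A.\ J.\ de Jong and R.\ Friedman, \emph{On the geometry of principal homogeneous spaces}, Amer.\ J.\ Math.\ 133 (2011).

\bibitem{Del} P.\ Deligne, \emph{Th\'eorie de Hodge II}, Publ.\ Math.\ IH\'ES 40 (1971).

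\bibitem{Gri} P.\ Griffiths, \emph{On the periods of certain rational integrals I, II}, Ann.\ of Math.\ 90 (1969).

\bibitem{HK1} S.\ Howe and C.\ Klevdal, \emph{Admissible pairs and $p$-adic Hodge structures I: Transcendence of the de Rham lattice}, preprint, 2023.

\bibitem{HK2} S.\ Howe and C.\ Klevdal, \emph{Admissible pairs and $p$-adic Hodge structures II: The bi-analytic Ax-Lindemann theorem}, preprint, 2023.

\bibitem{KM} N.\ Katz and W.\ Messing, \emph{Some consequences of the Riemann hypothesis for varieties over finite fields}, Invent.\ Math.\ 23 (1974).

\bibitem{Kis} M.\ Kisin, \emph{Crystalline representations and $F$-crystals}, in: Algebraic geometry and number theory, Progr.\ Math.\ 253, Birkh\"auser, 2006.

\bibitem{LV} B.\ Lawrence and A.\ Venkatesh, \emph{Diophantine problems and $p$-adic period mappings}, Invent.\ Math.\ 221 (2020).

\bibitem{LZ} R.\ Liu and X.\ Zhu, \emph{Rigidity and a Riemann-Hilbert correspondence for $p$-adic local systems}, Invent.\ Math.\ 207 (2017).

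\bibitem{Pet} A.\ Petrov, \emph{Rigid-analytic varieties with projective reduction violating Hodge symmetry}, Compos.\ Math.\ 157 (2021).

\bibitem{Poo} B.\ Poonen, \emph{Bertini theorems over finite fields}, Ann.\ of Math.\ 160 (2004).

\bibitem{vdPS} M.\ van der Put and M.\ Singer, \emph{Galois theory of linear differential equations}, Springer, 2003.

\bibitem{RR} M.\ Rapoport and M.\ Richartz, \emph{On the classification and specialization of $F$-isocrystals with additional structure}, Compos.\ Math.\ 103 (1996).

\bibitem{Sch} P.\ Scholze, \emph{$p$-adic Hodge theory for rigid-analytic varieties}, Forum Math.\ Pi 1 (2013).

\bibitem{Ser} J.-P.\ Serre, \emph{Groupes alg\'ebriques associ\'es aux modules de Hodge-Tate}, Ast\'erisque 65 (1979).

\bibitem{Shi} K.\ Shimizu, \emph{A $p$-adic monodromy theorem for de Rham local systems}, Compos.\ Math.\ 158 (2022).

\bibitem{Tat} J.\ Tate, \emph{Classes d'isog\'enie des vari\'et\'es ab\'eliennes sur un corps fini}, S\'eminaire Bourbaki 352 (1968).

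\bibitem{Voi} C.\ Voisin, \emph{Hodge theory and complex algebraic geometry II}, Cambridge University Press, 2003.

\end{thebibliography}

\end{document}
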